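# The sharp dependence on the degree in projective dimension growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an integral variety $X\subset\mathbb P^n_{\mathbb Q}$ of dimension $m\ge1$ and degree $d\ge5$ has $O_n(d^{2-2/(m+2)}B^m)$ rational points of height at most $B$. The exponent of $d$ is optimal for every $n>m$. This solves a problem of Cluckers and Glazer in every dimension and codimension, with no logarithmic loss. For hypersurfaces in $\mathbb P^n$ with $n\ge3$, we determine the largest possible number of points for all $d\ge5$ and all $B$, up to a factor depending only on $n$. We also prove Dehennin's sublinear Schwartz–Zippel conjecture.

## 1. Introduction

For $x\in\mathbb P^n(\mathbb Q)$, let $H(x)$ be the Euclidean length of a primitive integer vector representing $x$. Using the maximum norm would change only the constants below. For $B\ge1$, let $N(X,B)$ be the number of rational points of $X$ with $H(x)\le B$.

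### Previous results

The uniform dimension growth conjecture, which goes back to Heath-Brown and Serre, asserts that $N(X,B)\ll_{n,d,\varepsilon}B^{m+\varepsilon}$ for integral $X\subset\mathbb P^n_{\mathbb Q}$ of dimension $m$ and degree $d\ge2$. It was proved for $d=2$ by Heath-Brown [HB], for $d\ge6$ by Browning, Heath-Brown and Salberger [BHS], and for $d\ge4$ by Salberger [Sa]. A recent preprint of Huang and Liu [HL] treats $d=3$.

The correct dependence on $d$ has remained open. Castryck, Cluckers, Dittmann and Nguyen [CCDN, Theorem 1] proved that, for some exponent $e(n)$,
$$N(X,B)\ll_n d^{e(n)}B^m\qquad(d\ge5).\tag{1}$$
Binyamini, Cluckers and Kato [BCK] obtained $O_n(d^2B^m(\log B)^{\kappa(n)})$ for hypersurfaces with $d\ge4$ and $B>2$. Dehennin [De] extended this to all codimensions and lowered the exponent of $d$ in several low-dimensional cases.

In the other direction, Cluckers and Glazer [CG] constructed integral hypersurfaces with $N(X,B)\gg_n d^{2-2/n}B^{n-1}$. They asked for the optimal exponent, both for hypersurfaces and in general codimension, and suggested that further improvements would come from the upper bounds. The problem is restated in Cluckers's survey [Cl, §5.1], which proposes the conjectural bound $O(dB)$ for plane curves.

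The table gives the exponent of $d$ for hypersurfaces in $\mathbb P^n$.

| | $n=2$ | $n=3$ | $n=4$ | $n=5$ | $n\ge6$ |
|---|---|---|---|---|---|
| Previous lower bound [CG] | $1$ | $4/3$ | $3/2$ | $8/5$ | $2-2/n$ |
| Previous upper bound, with powers of $\log B$ [CG, De, BCK] | $4/3$ | $3/2$ | $92/55$ | $209/105$ | $2$ |
| This paper, both bounds, no logarithms | $4/3$ | $3/2$ | $8/5$ | $5/3$ | $2-2/(n+1)$ |

### New results

**Theorem A.** *Let $X\subset\mathbb P^n_{\mathbb Q}$ be an integral variety of dimension $m\ge1$ and degree $d\ge5$. Then*
$$N(X,B)\ll_n d^{\,2-\frac2{m+2}}B^m\qquad(B\ge1).$$
*More precisely, if the linear span of $X$ has dimension $\ell$, then*
$$N(X,B)\ll_n d^{\,1+\frac m{\ell+1}}B^m.$$

The second bound implies the first, since $\ell\ge m+1$. For curves it was known up to logarithms [De, Theorem 4], and Dehennin asked for an analogue in higher dimension.

**Theorem B.** *For all $n\ge2$, $d\ge2$ and $B\ge1$, there is a geometrically integral hypersurface $X\subset\mathbb P^n_{\mathbb Q}$ of degree $d$ with*
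$$N(X,B)\gg_n\begin{cases}\min\big(B^{n+1},\ d^{\,2-\frac2{n+1}}B^{n-1}\big)&\text{if }n\ge3,\\ \min(B^3,\ d^2)&\text{if }n=2.\end{cases}$$

For $n=2$ and $B=d^{2/3}$ this gives $\gg d^{4/3}B$ points, so the conjectural bound $O(dB)$ is false. Embedding $\mathbb P^{m+1}$ in $\mathbb P^n$ shows that the exponent $2-2/(m+2)$ in Theorem A is optimal for all $n>m\ge1$. Together with the trivial bound $O(B^{n+1})$, the two theorems give the following.

**Corollary.** *For $n\ge3$, $d\ge5$ and $B\ge1$,*
$$\max_X N(X,B)\asymp_n\min\big(B^{n+1},\ d^{\,2-\frac2{n+1}}B^{n-1}\big),$$
*where $X$ ranges over the integral hypersurfaces of degree $d$ in $\mathbb P^n_{\mathbb Q}$.*

Our third theorem is Conjecture 2 of [De].

**Theorem C.** *Let $X\subset\mathbb P^n$ be an algebraic set, possibly reducible, of pure dimension $m<n$ and degree $d$. Then*
$$N(X,B)\ll_n d^{\frac n{n+1}}B^{m+1}\qquad(B\ge1).$$

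Dehennin proved this for unions of linear spaces, for $n=2$, and up to logarithms for $n=3$. He also showed that the exponent of $d$ cannot be lowered. From the conjecture he deduced the dimension growth bound $d^{2-2/(n+1)}B^m(\log B)^\kappa$. Theorem A goes beyond this conditional result: it has no logarithm, and its exponent does not grow with the codimension.

We work only over $\mathbb Q$, and we prove no new dimension growth bound for $d\le4$. We do not claim that the refined exponent $1+m/(\ell+1)$ is optimal when $\ell>m+1$.

### Method

The shortest integer linear forms vanishing at a rational point define a flag of linear spaces through it. Points for which these forms have prescribed dyadic lengths behave like a rectangular grid. This gives Theorem C. Covering points by linear spaces of small height is a classical idea, used in this setting in [De, Proposition 3.1]; here we use the whole flag.

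For Theorem A we average a bound for curves over linear sections adapted to the flag. The curve bound combines the determinant method of Bombieri and Pila [BP] with the decomposition into $O(d^2)$ arcs and the use of Pólya's criterion due to Binyamini, Cluckers and Novikov [BCN]. We also change the lattice basis on each arc, which removes all losses at the critical height $B\asymp d^{n/(n+1)}$. A small loss remains at larger heights. We remove it by replacing points on linear subspaces of $X$ with points of smaller height on the same subspaces.

For $d>8n^3(n+1)$ the proof uses no earlier dimension growth theorem. We use (1) for the remaining degrees.

### Conventions and standard facts

Implied constants depend only on $n$, except in §3. The degree of an algebraic set is the sum of the degrees of its irreducible components over $\mathbb C$. We use Bézout's inequality $\deg(Y\cap Z)\le\deg Y\deg Z$ [Fu, Example 12.3.1]. Vectors are also regarded as linear forms, via the dot product.

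Let $\Lambda$ be a lattice of rank $q\le n+1$ with successive minima $\mu_1\le\dots\le\mu_q$. We use the following facts (see [Ca], [Sc]).

* **(L1)** We have $\mu_1\cdots\mu_q\asymp\det\Lambda$, and $\Lambda$ has a basis with $|b_i|\ll\mu_i$. In particular, $\mu_q\ll\det\Lambda$ if $\Lambda\subset\mathbb Z^{n+1}$.
* **(L2)** The number of vectors of length at most $t$ is $\asymp\prod_i\max(1,t/\mu_i)$. If $q\ge2$ and $t/\mu_q$ exceeds a suitable constant, then $\gg t^q/\det\Lambda$ of them are primitive.
* **(L3)** If $M\subset\mathbb Z^{n+1}$ is primitive, its orthogonal lattice $M^\perp\subset\mathbb Z^{n+1}$ has determinant $\det M$.

## 2. Flags of rational points

Fix a total order on $\mathbb Z^{n+1}$ in which shorter vectors come first. For $x\in\mathbb P^n(\mathbb Q)$, the lattice $x^\perp$ of integer linear forms vanishing at $x$ has rank $n$ and determinant $H(x)$. For $1\le i\le n$, let $v_i(x)$ be the first vector of $x^\perp$ outside the span of $v_1(x),\dots,v_{i-1}(x)$. The lengths $|v_i(x)|$ are the successive minima of $x^\perp$.

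Let $M_i(x)$ be the primitive lattice of rank $i$ containing $v_1(x),\dots,v_i(x)$, and let $L_i(x)\subset\mathbb P^n$ be its zero set. Thus
$$\mathbb P^n=L_0(x)\supset L_1(x)\supset\dots\supset L_n(x)=\{x\}.$$

The *type* of $x$ is the nondecreasing sequence $\lambda=(\lambda_1,\dots,\lambda_n)$ of powers of two with $\lambda_i\le|v_i(x)|<2\lambda_i$. Let $S_\lambda$ be the set of points of type $\lambda$. Put
$$h_i=\lambda_1\cdots\lambda_i,\qquad D_i=h_{i-1}\lambda_i^{n+2-i}=h_i\lambda_i^{n+1-i},\qquad P_k=D_{k+1}\cdots D_n,$$
with $h_0=P_n=1$. For $x\in S_\lambda$, (L1) gives $\det M_i(x)\asymp h_i$ and $H(x)\asymp h_n$. Also
$$D_{i+1}/D_i=(\lambda_{i+1}/\lambda_i)^{n+1-i}\ge1.\tag{2}$$

**Lemma 1.** *Among the points $x\in S_\lambda$ with a given $L_{i-1}(x)$, there are $O(D_i)$ possibilities for $L_i(x)$.*

*Proof.* The lattice $M=M_{i-1}(x)$ is fixed, and $L_i(x)$ is determined by the coset $v_i(x)+M$. By (L2), this coset contains $\gg\lambda_i^{i-1}/h_{i-1}$ vectors of length at most $3\lambda_i$. There are $O(\lambda_i^{n+1})$ such integer vectors in all. ∎

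The next lemma is a Schwartz–Zippel bound for $S_\lambda$, viewed as a grid of size $D_1\times\dots\times D_n$.

**Lemma 2.** *Let $Y\subset\mathbb P^n_{\mathbb C}$ have pure codimension $k$ and degree $e$, where $1\le k\le n$.*

1. *We have $\#(Y\cap S_\lambda)\ll\min(e,D_1\cdots D_k)\,P_k$.*
2. *For $k\le j<n$, the number of $x\in Y\cap S_\lambda$ with $L_j(x)\not\subset Y$ is $O(eP_k\lambda_j/\lambda_{j+1})$.*

*Proof.* Lemma 1 gives $\#S_\lambda\ll D_1\cdots D_n$. The other bounds are linear in $e$, so we may assume that $Y$ is irreducible.

For each $x\in Y\cap S_\lambda$, choose a chain
$$Y=Z_0(x)\supset Z_1(x)\supset\dots\supset Z_n(x)=\{x\},$$
where $Z_i(x)$ is an irreducible component of $Z_{i-1}(x)\cap L_i(x)$ containing $x$. Since $Z_{i-1}(x)\subset L_{i-1}(x)$, each step either leaves the variety unchanged or lowers its dimension by one. Hence the set $I(x)=\{i:Z_i(x)\ne Z_{i-1}(x)\}$ has $n-k$ elements. We claim that, for each set $I$,
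$$\#\{x:I(x)=I\}\ll e\prod_{i\in I}D_i.\tag{3}$$

Let $w_i$ be the sum of $\deg Z$ over the distinct pairs $(L,Z)=(L_i(x),Z_i(x))$ arising from points with $I(x)=I$. Then $w_0\le e$, and $w_n$ is the left side of (3). If $i\in I$, Lemma 1 and Bézout's inequality give $w_i\ll D_iw_{i-1}$.

Suppose $i\notin I$, and let $x,x'$ give the same pair $(L,Z)$ at step $i-1$. Then $x'\in Z\subset L_i(x)$, so $v_i(x)$ vanishes at $x'$. It lies outside $M_{i-1}(x)=M_{i-1}(x')$, so $v_i(x')$ comes no later than $v_i(x)$ in our order. By symmetry $v_i(x)=v_i(x')$. Thus $x$ and $x'$ give the same pair at step $i$, and $w_i\le w_{i-1}$. This proves (3).

By (2), the product in (3) is at most $P_k$, which proves part 1.

If $I(x)$ contains $j+1,\dots,n$, then $\dim Z_j(x)=n-j$, so $L_j(x)=Z_j(x)\subset Y$. For the points in part 2, the set $I(x)$ therefore omits an index greater than $j$. By (2), the product in (3) is then at most $P_kD_k/D_{j+1}\le P_k\lambda_j/\lambda_{j+1}$. ∎

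**Lemma 3.** *Fix $\lambda_1,\dots,\lambda_k$, where $1\le k\le n$. The sum of $P_k$ over all types with these first entries and with $h_n\le B$ is $O(B^{n-k+1}/h_k)$.*

*Proof.* Comparing the exponent of each $\lambda_i$ gives
$$P_k=\frac{h_n^{\,n-k+1}}{h_k}\prod_{k<i<j\le n}\frac{\lambda_i}{\lambda_j}\le\frac{h_n^{\,n-k+1}}{h_k}\prod_{k<i<n}\frac{\lambda_i}{\lambda_{i+1}}.$$
The type is determined by $h_n$ and the ratios $\lambda_{i+1}/\lambda_i$ for $k<i<n$. All of these are powers of two, and summing the geometric series proves the lemma. ∎

**Proof of Theorem C.** Put $k=n-m$ and $E=D_1\cdots D_k$. Points of height at most $B$ have $h_n\ll B$, so Lemmas 2 and 3 give
$$N(X,B)\ll B^{m+1}\sum_{\lambda_1\le\dots\le\lambda_k}\frac{\min(d,E)}{h_k}.$$
Comparing exponents gives $E=h_k^{n+1}\prod_{i<j\le k}\lambda_i/\lambda_j$. Hence
$$\frac1{h_k}\le E^{-\frac1{n+1}}\prod_{i<k}\Big(\frac{\lambda_i}{\lambda_{i+1}}\Big)^{\frac1{n+1}}.$$
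The tuple $(\lambda_1,\dots,\lambda_k)$ is determined by $E$ and its consecutive ratios. The sums over the ratios converge, and
$$\sum_{E=1,2,4,\dots}\min(d,E)\,E^{-\frac1{n+1}}\ll d^{\frac n{n+1}}.\qquad∎$$

We also need to know that every rational linear space of positive dimension occurs in the flags of many points.

**Lemma 4.** *There is a constant $C_1=C_1(n)\ge1$ with the following property. Let $M\subset\mathbb Z^{n+1}$ be primitive of rank $j$, where $1\le j<n$, with determinant $h$ and all successive minima at most $t$. If $B\ge C_1ht^{n-j}$, then there are $\gg B^{n+1-j}/h$ points $y$ with $H(y)\le B$ and $M_j(y)=M$.*

*Proof.* Put $q=n-j\ge1$, and note that $t\ge1$. By (L1)–(L3), if $C_1$ is large there are $\gg B^{q+1}/h$ points $y$ with $H(y)\le B$ and $M\subset y^\perp$. Call such a point *bad* if $y^\perp\setminus M$ contains a vector of length at most $t$. Every other such point has $M_j(y)=M$.

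Let $\Gamma$ be the orthogonal projection of $\mathbb Z^{n+1}$ to the real span of $M^\perp$. It has rank $q+1$ and determinant $1/h$, and its successive minima $\nu_i$ are at most $1$. A bad point is orthogonal to a primitive vector $w\in\Gamma$ with $|w|\le t$.

The preimage $M_w\subset\mathbb Z^{n+1}$ of $\mathbb Zw$ is primitive, with determinant $h|w|$. In particular $1\le h|w|\le B$. The lattice $M_w^\perp$ has rank $q$ and contains $O(B^q/(h|w|))$ vectors of length at most $B$. So the number of bad points is
$$\ll B^q\sum_{\substack{w\in\Gamma\text{ primitive}\\|w|\le t}}\frac1{h|w|}.$$

Fix a shortest nonzero vector $w_1\in\Gamma$. The terms $\pm w_1$ contribute at most $2$ to the sum. If another primitive vector has length at most $\rho$, then $\rho\ge\nu_2$. By (L1) and (L2), the number of such vectors is then
$$\ll h\prod_{i=1}^{q+1}\max(\nu_i,\rho)\le h\rho^2\max(1,\rho)^{q-1}.$$
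Summing over dyadic $\rho\le2t$ shows that the sum over $w$ is $O(t^q)$. The number of bad points is thus $O(B^qt^q)=O(C_1^{-1}B^{q+1}/h)$. For large $C_1$ this is at most half of the total. ∎

## 3. Lattice points on curves

In this section fix integers $k\ge2$ and $r\ge4k$. Implied constants depend only on $k$ and $r$. Put
$$s=\binom{r+2}2,\qquad\eta=\frac4{r+3}=\frac{2r}{s-1},$$
so that $k\eta<1$.

Call an irreducible curve $C\subset\mathbb P^k_{\mathbb C}$ *$r$-good* if it lies in no hyperplane and some $s$ forms of degree $r$ are linearly independent on it. An irreducible curve of degree greater than $r$ that spans $\mathbb P^k$ is $r$-good, because a general projection maps it onto an irreducible plane curve of the same degree.

**Proposition 5.** *Let $C\subset\mathbb P^k_{\mathbb C}$ be $r$-good of degree $e$. Let $\Lambda\subset\mathbb R^{k+1}$ be a lattice of full rank, let $B>0$, and put $V=B^{k+1}/\det\Lambda$. The number of points of $C$ represented by a vector of $\Lambda$ of length at most $B$ is*
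$$\ll e^2+e^{2-k\eta}V^\eta.$$

*Proof.* Rescale so that $B=1$. If $C$ differs from its complex conjugate, it has at most $e^2$ real points. So assume that $C$ is defined over $\mathbb R$. We discard its $O(e^2)$ singular points and work on its normalization $\widetilde C$, which has genus $g\le e^2$. By symmetry, it suffices to count points with $|z_j|\le|z_0|$ for all $j$. The functions $y_j=z_j/z_0$, for $1\le j\le k$, are nonconstant and have degree at most $e$ on $\widetilde C$.

*Step 1: decomposition into arcs.* Write $\partial_i=d/dy_i$. The differential $dy_i$ has at most $2g+2e$ zeros. For a nonconstant rational function $f$, the differential $df$ has at most $2\deg f$ poles. Both counts include multiplicity. Hence
$$\deg\partial_if\le2\deg f+2g+2e.$$
Any function obtained from the $y_j$ and constants by a bounded number of additions, multiplications and derivations $\partial_i$ therefore has degree $O(e^2)$.

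Let $U$ be the space of functions on $\widetilde C$ given by real polynomials of degree at most $r$ in the $y_j$. Choose a basis $f_1,\dots,f_\nu$ consisting of monomials; here $\nu=O(1)$. Consider, for all $i$ and $j$, the functions
$$y_j\pm1,\qquad\partial_iy_j\pm1,\qquad\partial_i^ay_j\quad(a\le s+1),\qquad\operatorname{Wr}_{\partial_i}(f_1,\dots,f_a)\quad(a\le\nu),$$
where $\operatorname{Wr}$ denotes the Wronskian. None of these Wronskians vanishes identically.

Remove from $\widetilde C(\mathbb R)$ the zeros and poles of the $dy_i$ and of all listed functions that are not identically zero. This removes $O(e^2)$ points. Each circle of $\widetilde C(\mathbb R)$ contains a pole or a critical point of $y_1$, so what remains consists of $O(e^2)$ open arcs. We need only the arcs on which all $|y_j|<1$.

On such an arc, choose $i$ so that $|dy_i|$ is maximal at one point. Then $|\partial_iy_j|\le1$ on the whole arc, for every $j$. Using $t=y_i$ as parameter, write the arc as $\{(1:\phi(t)):t\in J\}$, where $J\subset(-1,1)$ is an open interval. We have three properties.

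* **(a)** The sum of $|J|$ over the arcs is at most $2ke$.
* **(b)** A nonzero element of $U$ has $O(1)$ zeros on each arc.
* **(c)** We have $|\phi_j'|\le1$, and $|\phi_j^{(a)}(t)|\ll\operatorname{dist}(t,\partial J)^{1-a}$ for $1\le a\le s$.

Property (a) holds because each $y_i$ takes each value at most $e$ times. Property (b) is Pólya's theorem [Po]: if the initial Wronskians of $\nu$ functions have no zeros on an interval, then a nontrivial linear combination has fewer than $\nu$ zeros there.

For (c), use induction on $a$. For $a<s$, the function $\psi=\phi_j^{(a)}$ has monotone derivative. Thus $\psi'(t)$ lies between the difference quotients of $\psi$ on $[t-\rho,t]$ and $[t,t+\rho]$. Take $\rho=\frac12\operatorname{dist}(t,\partial J)$.

*Step 2: a subinterval.* Let $J'\subset J$ have length $\rho$, and fix $t_0\in J'$. For each point to be counted with parameter in $J'$, choose a representative $z\in\Lambda$ with $|z|\le1$. Call the set of these vectors $E$. The linear map
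$$Az=\Big(z_0,\ \frac{z_1-\phi_1(t_0)z_0}\rho,\ \dots,\ \frac{z_k-\phi_k(t_0)z_0}\rho\Big)$$
sends $E$ into $[-1,1]^{k+1}$. The lattice $A\Lambda$ has determinant $1/T$, where $T=V\rho^k$.

If $E$ lies in a hyperplane, then $\#E=O(1)$ by (b). Otherwise all successive minima of $A\Lambda$ are $O(1)$, which forces $T\gg1$. In particular, there is a constant $c_0>0$ such that
$$\#E=O(1)\quad\text{if }\rho\le2c_0V^{-1/k}.\tag{4}$$
We claim also that
$$\#E\ll1+T^\eta\quad\text{if }\operatorname{dist}(J',\partial J)\ge\rho.\tag{5}$$

To prove (5), we may assume that $E$ spans $\mathbb R^{k+1}$. Every nonzero vector of the dual lattice of $A\Lambda$ then has length $\gg1$. The dual lattice has determinant $T$, so by (L1) it has a basis $\xi_0,\dots,\xi_k$ with $|\xi_i|\ll T$.

The monomials of degree $r$ in the linear forms $\xi_i\cdot Az$ span all forms of degree $r$. Choose $s$ of them, $G_1,\dots,G_s$, that are independent on $C$. They take integer values on $\Lambda$. By (c), for $t_0+\rho\theta\in J'$ the functions
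$$g_a(\theta)=G_a\big(1,\phi(t_0+\rho\theta)\big)$$
and their derivatives of order at most $s$ are $O(T^r)$.

Suppose that $z^{(1)},\dots,z^{(s)}\in E$ have parameters $\theta_1,\dots,\theta_s$ in an interval of length $\delta$. Since $|z_0^{(b)}|\le1$, taking divided differences gives
$$\big|\det\big(G_a(z^{(b)})\big)\big|\le\big|\det\big(g_a(\theta_b)\big)\big|\ll T^{rs}\delta^{s(s-1)/2}.$$
The left side is an integer. It therefore vanishes if $\delta$ is a sufficiently small constant times $T^{-\eta}$. Hence a nontrivial real combination of the $G_a$ vanishes at all vectors of $E$ with parameter in that interval. By (b), there are $O(1)$ such vectors. Since $\theta$ ranges over an interval of length one, (5) follows.

*Step 3: summation.* Cover $J=(\alpha,\beta)$ by the intervals $[\alpha+\rho,\alpha+2\rho]$ and $[\beta-2\rho,\beta-\rho]$ for $\rho=|J|/4,|J|/8,\dots$. Those with $\rho\le c_0V^{-1/k}$ lie in two intervals to which (4) applies. Each of the others contributes $O((V\rho^k)^\eta)$, by (5). So the arc contributes $O(1+V^\eta|J|^{k\eta})$ points. Finally, there are $O(e^2)$ arcs, so (a) and Hölder's inequality give
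$$\sum|J|^{k\eta}\ll(e^2)^{1-k\eta}e^{k\eta}=e^{2-k\eta}.\qquad∎$$

## 4. Points of a given type on a variety of large degree

Put $r=8n^3(n+1)$ and $\varepsilon=1/(2n^2)$, and define $s$ and $\eta$ as in §3. Throughout this section, $X\subset\mathbb P^n_{\mathbb Q}$ is geometrically integral, lies in no hyperplane, and has dimension $m\ge1$ and degree $d>r$. Put
$$k=n-m+1,\qquad\tau=d^{1/(n+1)},\qquad N_\lambda=\#(X\cap S_\lambda).$$
Then $2\le k\le n$ and $k(n+1)\eta\le\varepsilon$.

For a tuple $u=(u_{k+1},\dots,u_n)$ of $m-1$ linear forms, let $\Pi_u\subset\mathbb P^n$ be their common zero set. If the forms are independent, then $\Pi_u\cong\mathbb P^k$. We first give a test for good curve sections whose degree in $u$ is independent of $d$.

**Lemma 6.** *Suppose $m\ge2$. There are a complex polynomial $W(z,u)$ and a complex form $G(z)$ with the following properties.*

1. *The polynomial $W$ is homogeneous in $z$. As a function of $u$, it is a form of degree $O(1)$ in the coordinates of $u_{k+1}\wedge\dots\wedge u_n$.*
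2. *If $x\in X\cap\Pi_u$ and $W(x,u)\ne0$, then $\dim\Pi_u=k$, and $x$ lies on an irreducible component of $X\cap\Pi_u$ that is an $r$-good curve in $\Pi_u$.*
3. *The form $G$ has degree $O(d)$ and does not vanish identically on $X$. If $x\in X$ and $G(x)\ne0$, then $W(x,u)\ne0$ for some complex $u$ with $x\in\Pi_u$.*

*Proof.* There are forms $F_1,\dots,F_{k-1}$ of degree at most $d$ that vanish on $X$ and have independent gradients at a general point of $X$. Indeed, choose $m+1$ coordinates that are algebraically independent on the cone over $X$. For each of the other $k-1$ coordinates, take the irreducible relation between it and the chosen ones. The Jacobian matrix with respect to these other coordinates is diagonal and generically invertible on $X$.

By Bertini's theorem and [Ha, Proposition 18.10], for general $u^0$ the section $C_0=X\cap\Pi_{u^0}$ is an irreducible curve of degree $d$ spanning $\Pi_{u^0}$. Moreover, at a general point $p$ of $C_0$ we have $p_0\ne0$, the gradients of the $F_i$ are independent, and the intersection is transverse. Since $d>r$, we can choose linear forms $f_0,\dots,f_k$ that are independent on $C_0$, and forms $g_1,\dots,g_s$ of degree $r$ that are independent on $C_0$.

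Let $\mathbf e=(1,0,\dots,0)$. Treating $u$ as a parameter, define a derivation by
$$\partial f=\det(\nabla F_1,\dots,\nabla F_{k-1},u_{k+1},\dots,u_n,\mathbf e,\nabla f).$$
Put
$$W(z,u)=z_0\operatorname{Wr}_\partial(f_0,\dots,f_k)\operatorname{Wr}_\partial(g_1,\dots,g_s),\qquad G(z)=W(z,u^0).$$
The coefficients of $\partial$ are forms in $z$ of a common degree $O(d)$, and they are linear in $u_{k+1}\wedge\dots\wedge u_n$. This gives property 1 and $\deg G=O(d)$.

Let $x\in X\cap\Pi_u$, with $x_0=1$, be a point at which the vector field $\partial$ is nonzero. The first $n$ columns of the determinant are then independent at $x$. So the equations $F_i(z)=0$, $u_j\cdot z=0$, $z_0=1$ define a smooth curve near $x$. Every component of $X\cap\Pi_u$ has dimension at least one, so $X\cap\Pi_u$ coincides with this curve near $x$. The field $\partial$ is tangent to the curve and equals $d/dt$ for a local parameter $t$. The two Wronskians are therefore ordinary Wronskians along the curve.

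If $W(x,u)\ne0$, then $x_0\ne0$. Also $\partial$ is nonzero at $x$, since otherwise each Wronskian would have a zero row. The preceding paragraph shows that the $f_i$ are independent on the component through $x$, and so are the $g_i$. This proves property 2.

At a general point $p\in C_0$, the forms $\nabla F_i(p)$ and $u_j^0$ are independent. They all vanish at $p$, whereas $\mathbf e$ does not. Thus, for $u=u^0$, the field $\partial$ is nonzero at $p$. Independent analytic functions have a Wronskian that is not identically zero, so $G$ does not vanish identically on $C_0$.

Finally, suppose $G(x)\ne0$, and normalize $x_0=1$. The forms $u_j=u_j^0-(u_j^0\cdot x)\mathbf e$ vanish at $x$ and define the same derivation as $u^0$. Hence $W(x,u)=G(x)\ne0$. ∎

**Proposition 7.** *For every type $\lambda$,*
$$N_\lambda\ll d^2P_k\,(1+\lambda_n/\tau)^\varepsilon.$$

*Proof.* Since $h_n^kh_k\le\lambda_n^{k(n+1)}$ and $k(n+1)\eta\le\varepsilon$, we have
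$$d^2+d^{2-k\eta}V^\eta\ll d^2(1+\lambda_n/\tau)^\varepsilon\qquad\text{whenever }V\ll h_n^kh_k.\tag{6}$$
If $m=1$, then $k=n$, and the result follows from (6) and Proposition 5 with $\Lambda=\mathbb Z^{n+1}$.

Suppose $m\ge2$. The set $X\cap\{G=0\}$ has pure codimension $k$ and degree $O(d^2)$. By Lemma 2 it contributes $O(d^2P_k)$ points. We count the other points by pairing them with linear sections.

Let $x\in X\cap S_\lambda$ with $G(x)\ne0$. Choose a basis $b_1,\dots,b_n$ of $x^\perp$ with $|b_i|\ll\lambda_i$, and consider the tuples
$$u_j=b_j+\sum_{i<j}a_{ij}b_i\qquad(k<j\le n).$$
As the $a_{ij}$ range over $\mathbb C$, the span of $u$ ranges over all complements of the span of $b_1,\dots,b_k$ in $x^\perp\otimes\mathbb C$. These complements are dense in the Grassmannian. By parts 1 and 3 of Lemma 6, $W(x,u)$ is therefore a nonzero polynomial of degree $O(1)$ in the $a_{ij}$.

Now restrict to integers $|a_{ij}|\le K\lambda_j/\lambda_i$, where $K=K(n)$ is large. Each variable takes at least $K$ values. By the classical Schwartz–Zippel lemma, $W(x,u)\ne0$ for at least half of the choices. Pair $x$ with all of the resulting tuples $u$. Their number is
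$$\gg\prod_{j>k}\lambda_j^{j-1}/h_{j-1}.\tag{7}$$
All these tuples satisfy $|u_j|\ll\lambda_j$. So, as $x$ varies, the total number of tuples that occur is
$$\ll\prod_{j>k}\lambda_j^{n+1}.\tag{8}$$

Fix a tuple $u$ that is paired with some $x$. Then $b_1,\dots,b_k,u_{k+1},\dots,u_n$ is a basis of $x^\perp$. In particular, the $u_j$ generate a primitive lattice. Its orthogonal lattice $\Lambda_u$ has rank $k+1$, and by (L3),
$$\det\Lambda_u=|u_{k+1}\wedge\dots\wedge u_n|\ge\frac{H(x)}{|b_1|\cdots|b_k|}\gg\frac{h_n}{h_k}.$$

Every point paired with $u$ is represented by a vector of $\Lambda_u$ of length $O(h_n)$, and it lies on an $r$-good component of $X\cap\Pi_u$. These components have total degree at most $d$. Apply Proposition 5 to each of them, with $V\ll h_n^kh_k$. Since $2-k\eta\ge1$, (6) shows that $u$ is paired with $O(d^2(1+\lambda_n/\tau)^\varepsilon)$ points.

The product in (8) divided by the product in (7) equals $P_k$. Counting the pairs in two ways proves the proposition. ∎

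The factor involving $\lambda_n$ would cost a small power of $B$. We now replace $\lambda_n$ by $\lambda_k$.

**Proposition 8.** *For every type $\lambda$,*
$$N_\lambda\ll d^2P_k\,(1+\lambda_k/\tau)^{1/2}.$$

*Proof.* We first show that, for $k\le j<n$,
$$N_\lambda\ll d^2P_k(1+\lambda_j/\tau)^\varepsilon+dD_1P_k\frac{\lambda_j}{\lambda_{j+1}}.\tag{9}$$

There are $O(D_1)$ possibilities for $L_1(x)$. Each cuts $X$ in a set of pure codimension $k$ and degree at most $d$. By part 2 of Lemma 2, the number of points with $L_j(x)\not\subset X$ is bounded by the second term of (9).

Let $\mathcal M$ be the set of lattices $M_j(x)$ for $x\in S_\lambda$ with $L_j(x)\subset X$. By Lemma 1, the number of these points is $O(P_j\,\#\mathcal M)$.

Put $q=n-j$. Apply Lemma 4 to each $M\in\mathcal M$, with $t=2\lambda_j$ and with height bound a large constant times $h_j\lambda_j^q$. We obtain
$$\gg h_j^q\lambda_j^{q(q+1)}=D_j^q$$
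points $y$ with $M_j(y)=M$ and $H(y)\ll h_j\lambda_j^q$. They lie on $X$, and different lattices $M$ give different points.

Let $\lambda'$ be the type of such a point $y$. The first $j$ minima of $y^\perp$ are those of $M$, so $\lambda_i'=\lambda_i$ for $i\le j$. The remaining $q$ entries are at least $\lambda_j$, and their product is $O(\lambda_j^q)$. Each of them is therefore $\asymp\lambda_j$. Thus only $O(1)$ types $\lambda'$ occur, and by (2) each satisfies
$$P_k(\lambda')\asymp D_{k+1}\cdots D_j\cdot D_j^q.$$
Proposition 7, applied to these types, gives
$$D_j^q\,\#\mathcal M\ll d^2\,D_{k+1}\cdots D_j\cdot D_j^q\,(1+\lambda_j/\tau)^\varepsilon.$$
Hence $P_j\,\#\mathcal M$ is bounded by the first term of (9), and (9) is proved.

Put $R=1+\lambda_k/\tau$. Let $j\ge k$ be the least index such that either $j=n$ or $\lambda_{j+1}>R^{n+1}\lambda_j$. Since $j-k\le n-2$,
$$1+\lambda_j/\tau\le R^{1+(n+1)(j-k)}\le R^{n^2},$$
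and so $(1+\lambda_j/\tau)^\varepsilon\le R^{1/2}$. If $j=n$, the result follows from Proposition 7. If $j<n$, use (9). Its second term is at most $d^2P_k$, because $D_1=\lambda_1^{n+1}\le dR^{n+1}$. ∎

## 5. Proof of Theorem A

Some coordinate projection to $\mathbb P^\ell$ is an isomorphism on the linear span of $X$. It preserves the degree and does not increase heights. So we may assume that $\ell=n$, and we must prove
$$N(X,B)\ll d^{1+m/(n+1)}B^m.$$
For $5\le d\le8n^3(n+1)$ this follows from (1). Assume that $d$ is larger, and define $k$, $\tau$ and $N_\lambda$ as in §4.

The geometric components of $X$ are Galois conjugate, so none lies in a rational hyperplane. Apply Lemma 2 to each of the $O(D_1)$ sections $X\cap L_1(x)$. This gives
$$N_\lambda\ll dD_1P_k=d^2P_k(\lambda_1/\tau)^{n+1}.\tag{10}$$

If $X$ is geometrically integral, Proposition 8 applies. Otherwise, every rational point lies on all of its geometric components. Choose two of them, $Z$ and $Z'$. A cone over a general projection of $Z'$ is a hypersurface of degree at most $d$ containing $Z'$ but not $Z$. Its intersection with $Z$ contains $X(\mathbb Q)$ and has pure codimension $k$ and degree at most $d^2$. Lemma 2 then gives $N_\lambda\ll d^2P_k$. So the conclusion of Proposition 8 holds in both cases.

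Put $\sigma_i=\lambda_i/\tau$. Combine (10) with Proposition 8, and sum over $\lambda_{k+1},\dots,\lambda_n$ using Lemma 3. Since $n-k+1=m$, we obtain
$$N(X,B)\ll d^2\tau^{-k}B^m\sum_{\sigma_1\le\dots\le\sigma_k}\frac{\min\big(\sigma_1^{n+1},\,(1+\sigma_k)^{1/2}\big)}{\sigma_1\cdots\sigma_k}.$$
Here each $\sigma_i$ ranges over a geometric progression of ratio $2$.

The terms with $\sigma_1\le1$ contribute
$$\ll\sum_{\sigma_1\le1}\sigma_1^{n+1-k}=\sum_{\sigma_1\le1}\sigma_1^m\ll1.$$
The terms with $\sigma_1>1$ contribute
$$\ll\sum_{\sigma_1,\dots,\sigma_k>1}(\sigma_1\cdots\sigma_k)^{-1/2}\ll1.$$
Finally, $d^2\tau^{-k}=d^{1+m/(n+1)}$. ∎

## 6. Proof of Theorem B

As in [CG], we find an integral hypersurface containing the intersection of two reducible ones. Our two hypersurfaces are unions of hyperplanes of small height.

**Lemma 9.** *Let $n\ge2$, and let $F,G\in\mathbb Q[z_0,\dots,z_n]$ be coprime nonconstant forms of degree less than $d$. Some geometrically integral hypersurface of degree $d$ over $\mathbb Q$ contains $\{F=G=0\}$.*

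*Proof.* Consider the linear system of all forms $AF+A'G$ of degree $d$. It has no fixed component. Every $z_i/z_0$ is a ratio of two of its members, so the associated rational map has image of dimension $n\ge2$. By Bertini's theorem, the general member is geometrically integral. The members defined over $\mathbb Q$ are Zariski dense in the system. ∎

For $t\ge1$, let $\mathcal M_t$ be the set of primitive rank two sublattices of $\mathbb Z^{n+1}$ with both successive minima at most $t$. Each has determinant at most $t^2$.

**Lemma 10.** *For $n\ge2$ and $t\ge1$, we have $\#\mathcal M_t\gg t^{2(n+1)}$.*

*Proof.* By Schmidt [Sc, Theorem 1], for $T\ge1$ there are $\asymp T^{n+1}$ primitive rank two sublattices of determinant at most $T$. By the argument of Lemma 1, the number of primitive rank two sublattices whose minima have dyadic sizes $\lambda_1\le\lambda_2$ is
$$\ll D_1D_2=(\lambda_1\lambda_2)^{n+1}\lambda_1/\lambda_2.$$
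So $O(\theta T^{n+1})$ of them have determinant at most $T$ and $\lambda_1/\lambda_2\le\theta$. Take $\theta$ to be a small constant. The remaining $\gg T^{n+1}$ lattices have both minima $O(T^{1/2})$. This proves the lemma for large $t$. For bounded $t$, it suffices that $\mathcal M_1$ is nonempty. ∎

To prove Theorem B, let $C_1$ be the constant of Lemma 4 and put
$$t=\min\Big(\tfrac13d^{1/(n+1)},\ (B/C_1)^{1/n}\Big).$$

If $t<1$, then $d$ or $B$ is bounded. Apply Lemma 9 with $F=z_0$ and $G=z_1$. The resulting hypersurface has $\gg B^{n-1}$ points of height at most $B$ if $n\ge3$, and at least one if $n=2$. This suffices.

Suppose $t\ge1$. There are fewer than $(3t)^{n+1}\le d$ hyperplanes defined by integer forms of length at most $t$. For each $M\in\mathcal M_t$, its zero set $L_M$ is the intersection of two of them. Colour the hyperplanes red or blue, independently and uniformly at random. For some colouring, at least half of the spaces $L_M$ lie on both a red and a blue hyperplane.

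Let $F$ and $G$ be the products of the equations of the red and the blue hyperplanes, respectively. Lemmas 9 and 10 give a geometrically integral hypersurface $X$ of degree $d$ containing $\gg t^{2(n+1)}$ of the spaces $L_M$.

If $n=2$, these spaces are distinct points of height at most $t^2\le B$. Hence
$$N(X,B)\gg t^6\gg\min(d^2,B^3).$$

If $n\ge3$, then $B\ge C_1t^n\ge C_1(\det M)t^{n-2}$. By Lemma 4, each $L_M$ contains $\gg B^{n-1}/t^2$ points $y$ of height at most $B$ with $M_2(y)=M$. Different lattices give different points. Therefore
$$N(X,B)\gg t^{2n}B^{n-1}\gg\min\big(d^{\,2-\frac2{n+1}}B^{n-1},\ B^{n+1}\big).\qquad∎$$
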